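\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fo}{\mathfrak{o}}
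\newcommand{\did}{\mathbf{d}}
\newcommand{\die}{\mathbf{e}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\uH}{\underline{H}}
\newcommand{\gdim}{\operatorname{grdim}}
\newcommand{\ho}{\operatorname{Hom}}
\newcommand{\Hp}{\operatorname{Hom}_\Pi}
\newcommand{\Ex}{\operatorname{Ext}^1_\Pi}
\newcommand{\hp}{\operatorname{hom}_\Pi}
\newcommand{\ex}{\operatorname{ext}^1_\Pi}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Ton}{\Theta^{\mathrm{on}}}
\newcommand{\Tout}{\Theta^{\mathrm{out}}}
\newcommand{\onto}{\twoheadrightarrow}

\title{Primitive ideals, orbital varieties and projective functors in terms of Lusztig's characteristic variety in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove Melnikov's conjecture that inclusion of primitive ideals and inclusion of orbital variety closures define the same order on standard tableaux. In fact, neither order contains the other. We also disprove the indecomposability conjecture of Kildetoft and Mazorchuk for projective functors in type $A$. The counterexamples come from Jacquet modules of irreducible representations of $p$-adic general linear groups, which we construct by computing poles of intertwining operators as dimensions of Hom-spaces over the preprojective algebra. No computer calculation is needed.
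\end{abstract}

\section{Introduction}
The primitive ideals of $U(\mathfrak{sl}_n)$ with trivial central character and the orbital varieties of $\mathfrak{sl}_n$ are both indexed by standard tableaux. Since the work of Joseph \cite{Jos} and of Borho and Brylinski \cite{BB}, the second family has been regarded as the classical limit of the first, and the two inclusion orders have been expected to agree. On the algebraic side inclusions are detected by projective functors. A second expectation, special to type $A$, is that an indecomposable projective functor never splits a simple module. We show that both expectations fail.

We first fix the notation needed to state them. Let $\uH_w$, $w\in\Sn$, be the Kazhdan--Lusztig basis of the Hecke algebra of the symmetric group \cite{KL}, and write
\[\uH_u\uH_y=\sum_w h_{u,y,w}\uH_w,\qquad h_{u,y,w}\in\mathbb{N}[v^{\pm1}].\]
We put $y\le_L w$ if $h_{u,y,w}\ne0$ for some $u$, and $u\le_R w$ if $h_{u,y,w}\neq0$ for some $y$. Let $L_w$ be the simple $\mathfrak{sl}_n$-module of highest weight $w\cdot0$, and let $I_w$ be the annihilator of $L_{ww_0}$. By the work of Joseph and Vogan \cite{Vog} and the Kazhdan--Lusztig character formula, $I_y\subseteq I_w$ if and only if $y\le_Lw$. On the geometric side, let $B$ be the group of invertible upper triangular matrices, let $E_{ij}$ be the matrix units, and set
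\[\cV_w=\overline{\mathrm{Ad}(B)\,\mathrm{span}\{E_{ij}: i<j,\ w(i)<w(j)\}}.\]
These are the closures of the orbital varieties. Both $I_w$ and $\cV_w$ determine, and are determined by, the recording tableau of $w$, \emph{cf.} \cite{KL}, \cite{Jos}, \cite{Ste}. In other words,
\begin{equation}\label{E:cells}
y\sim_Lw\iff I_y=I_w\iff\cV_y=\cV_w.
\end{equation}

\begin{conjecture}[{Melnikov \cite{Mel}}]\label{C:order}
For all $y,w\in\Sn$ one has $I_y\subseteq I_w$ if and only if $\cV_y\supseteq\cV_w$.
\end{conjecture}

The computations in \cite{Mel} confirm this for $n\le10$. The implication from left to right is stated as a theorem in \cite{Mel} and \cite{Tas}, where it rests on the irreducibility of associated varieties of simple highest weight modules. Williamson \cite{Wil} showed that this irreducibility fails for $n=12$. His example removes the proof of the implication, but does not by itself decide it.

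For the second problem, let $\cO_0$ be the principal block of category $\cO$ for $\mathfrak{sl}_n$. Let $\theta_y$ be the indecomposable projective endofunctor of $\cO_0$ which sends the dominant Verma module to the projective cover of $L_y$, \emph{cf.} \cite{BG}.

\begin{conjecture}[{Kildetoft--Mazorchuk \cite{KM}}]\label{C:ind}
For all $y,w\in\Sn$ the module $\theta_yL_w$ is indecomposable or zero.
\end{conjecture}

Special cases are proved in \cite{CMZ} and \cite{KMM}, and the conjecture holds for $n\le7$ by \cite{CM}. In \cite{KMM} it is the missing link between Kostant's problem and the answer to it proposed by K{\aa}hrstr\"om.

We are not aware of an earlier counterexample to either conjecture. Our main results are the following.

\begin{maintheorem}\label{T:order}
Both implications in Conjecture \ref{C:order} are false.
\begin{enumerate}
\item For every $n\ge12$ there are $y,w\in\Sn$ with $I_y\subseteq I_w$ and $\cV_y\not\supseteq\cV_w$. For $n=12$ one can take, in one-line notation,
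\[y=(8,2,12,4,7,1,11,3,6,5,10,9),\qquad w=(4,1,8,7,3,2,12,11,6,5,10,9).\]
\item For every $n\ge17$ there are $y,w\in\Sn$ with $\cV_y\supseteq\cV_w$ and $I_y\not\subseteq I_w$.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{T:ind}
For every $n\ge18$ there are $y,w\in\Sn$, a module $M\ne0$ and an integer $c\ge2$ such that $\theta_yL_w\cong M^{\oplus c}$. As $n$ grows, arbitrarily large values of $c$ occur.
\end{maintheorem}

A multisegment $\fm$ determines an irreducible representation $\Z(\fm)$ of a $p$-adic general linear group. It also determines an irreducible component $C(\fm)$ of Lusztig's characteristic variety, whose points are modules over the preprojective algebra $\Pi$. In Theorem \ref{T:transfer} we attach permutations $y,w$ to a pair $\fm,\fn$ in such a way that
\begin{align*}
\cV_y\supseteq\cV_w&\iff\text{every module in $C(\fm)$ has a quotient in $C(\fn)$},\\
I_y\subseteq I_w&\iff\text{some $\Z(\fn)\otimes\Z(\fk)$ occurs in a Jacquet module of $\Z(\fm)$}.
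\end{align*}
Jacquet modules of irreducible representations are hard to compute in general, but for an irreducible product they are given by the Leibniz rule. To find suitable irreducible products we use the idea of Droschl \cite{Dro}: the poles of the intertwining operators between $\Z(\fm)$ and $\Z(\fn)$ can be read off from Hom-spaces between $C(\fm)$ and $C(\fn)$. We apply it to Leclerc's representation $\pi$, whose square is reducible \cite{Lec}. This produces representations $\sigma$ which contain $\pi$ in their Jacquet module and for which $\pi\times\sigma$ is irreducible. The Jacquet module of $\pi\times\sigma$ then contains the second summand of $\pi\times\pi$, which has no counterpart among the quotients of the generic $\Pi$-module. With two such factors $\sigma$ we reach $\pi\times\pi\times\pi$, which is not multiplicity free. This gives Theorem \ref{T:ind}.

Several ingredients have earlier sources. The two summands of $\pi\times\pi$ correspond to the pair of orbits found by Kashiwara and Saito \cite{KS}, whose singularity also underlies \cite{Wil}. The parity argument for Theorem \ref{T:order}(2) is in the spirit of Braden \cite{Bra}. The multiplicity behind Theorem \ref{T:ind} is akin to the failure of the $0$--$1$ conjecture, found by computer by McLarnan and Warrington \cite{McW}. The passage between quivers and pairs of flags follows Beilinson--Lusztig--MacPherson \cite{BLM} and Nakajima \cite{Nak}.

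Section \ref{S:hom} contains the computations with $\Pi$-modules and Section \ref{S:rep} those with representations. In Section \ref{S:flags} we pass to permutations and prove the two theorems.

\section{Homological algebra}\label{S:hom}
We begin with standard material, for which we refer to \cite{Lus91} and \cite[\S2]{LM25}.

Let $Q$ be the quiver $1\to2\to\dots\to N$ and $\Pi$ its preprojective algebra. A $\Pi$-module is a finite dimensional graded space $V=\bigoplus_{i=1}^NV_i$ over $\C$ with commuting operators $S$ and $T$ of degrees $1$ and $-1$. The module structures on a space of dimension vector $\did$ form a variety $\Lambda(\did)$, on which $G_\did=\prod_i\mathrm{GL}(V_i)$ acts. We write $\C_j$ for the simple module at $j$ and $\alpha_j$ for its dimension vector. Put
\[\langle\did,\die\rangle=\sum_i(\did_i\die_i-\did_i\die_{i+1}),\qquad(\did,\die)=\langle\did,\die\rangle+\langle\die,\did\rangle.\]
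Crawley-Boevey's formula \cite[Lemma 1]{Cra} reads
\begin{equation}\label{E:CB}
\dim\Ex(x,x')=\dim\Hp(x,x')+\dim\Hp(x',x)-(\gdim x,\gdim x').
\end{equation}
In particular, the left side is symmetric in $x$ and $x'$.

A multisegment $\fm$ is a finite formal sum of segments $[a,b]$ with $1\le a\le b\le N$. Multisegments parametrize the representations $M(\fm)$ of $Q$. We write $[a,b]\prec[c,d]$ if $a<c\le b+1\le d$. Then $\mathrm{Ext}^1_Q(M(\Delta),M(\Gamma))\neq0$ exactly when $\Delta\prec\Gamma$, and
\begin{equation}\label{E:homQ}
\dim\ho_Q(M([c,d]),M([a,b]))=\begin{cases}1&\text{if }a\le c\le b\le d,\\0&\text{otherwise.}\end{cases}
\end{equation}
We set $e(\fm)=\dim\mathrm{End}_Q(M(\fm))$.

A $\Pi$-module has \emph{type} $\fm$ if $(V,S)\cong M(\fm)$. The closure $C(\fm)$ of the set of modules of type $\fm$ is an irreducible component of $\Lambda(\gdim\fm)$, and every component is of this form for a unique $\fm$. For components $C,D$ we denote by $\hp(C,D)$ and $\ex(C,D)$ the minimal values of $\dim\Hp$ and $\dim\Ex$ on $C\times D$. These are also the generic values. We let $\varepsilon_j(\fm)=\dim\Hp(\C_j,x)$ for generic $x\in C(\fm)$. Finally, we write
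\[\fm\onto\fn\]
if every module in $C(\fm)$ has a quotient in $C(\fn)$. Having such a quotient is a closed condition, so it suffices to test it on generic modules.

The modules of type $\fm$ admit the following coordinates, see \cite[Lemme II.4]{MW} or \cite[\S2.3]{LM25}. Take a basis $f_{\Delta,r}$, where $\Delta$ runs over the segments of $\fm$ counted with multiplicity, and $r\in\Delta$. Put $f_{\Delta,r}=0$ for $r\notin\Delta$. Then, for $r\in\Delta$,
\begin{equation}\label{E:coord}
Sf_{\Delta,r}=f_{\Delta,r+1},\qquad Tf_{\Delta,r}=\sum_{\Gamma\prec\Delta}t_{\Delta,\Gamma}f_{\Gamma,r-1},
\end{equation}
and the scalars $t_{\Delta,\Gamma}$ can be chosen freely.

\subsection{Two general lemmas}
The first lemma is due to Crawley-Boevey and Schr\"oer \cite{CBS}. We include a short proof.

\begin{lemma}\label{L:open}
Let $\Ex(x_1,x_2)=0$, and let $U$ be a neighbourhood of $x_1$ in $\Lambda(\gdim x_1)$. Then every module in some neighbourhood of $x_1\oplus x_2$ has a direct summand isomorphic to a module in $U$.
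\end{lemma}
\begin{proof}
Let $x=x_1\oplus x_2\in\Lambda(\did)$, and let $\C^\times\subseteq G_\did$ be the subgroup which scales $x_1$. In the vector space of all pairs $(S,T)$, choose a $\C^\times$-stable complement $W$ to the tangent space of the orbit of $x$. Let $\Sigma\subseteq x+W$ be the subscheme defined by $ST=TS$. The action map $G_\did\times\Sigma\to\Lambda(\did)$ is smooth at $(1,x)$, and $T_x\Sigma\cong\Ex(x,x)$ by Voigt's lemma. By assumption this space is $\Ex(x_1,x_1)\oplus\Ex(x_2,x_2)$, on which $\C^\times$ acts trivially. Hence $\C^\times$ fixes all points of $\Sigma$ near $x$, which means that these points are block diagonal.
\end{proof}

We call a module $x$ \emph{orthogonal to $\C_j$} if $\Hp(x,\C_j)$, $\Hp(\C_j,x)$ and $(\gdim x,\alpha_j)$ all vanish. In this case $\Ex(x,\C_j)=0$ by \eqref{E:CB}.

\begin{lemma}\label{L:orth}
Let $x$ be orthogonal to $\C_j$ and let $0\to\C_j\to x'\to x''\to0$ be exact. Then $\dim\Ex(x,x')=\dim\Ex(x,x'')$.
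\end{lemma}
\begin{proof}
The long exact sequences give $\Hp(x,x')\cong\Hp(x,x'')$ and $\Hp(x'',x)\cong\Hp(x',x)$. Now apply \eqref{E:CB}.
\end{proof}

\subsection{Leclerc's component and its neighbours}
Let $N=5$, and set
\begin{gather*}
\fl=[4,5]+[2,4]+[3,3]+[1,2],\\
\fp'=[1,4]+[2,5],\qquad\fp''=[1,2]+[2,3]+[3,4]+[4,5],\qquad\fp=\fp'+\fp''.
\end{gather*}
The multisegments $\fl,\fp',\fp''$ have dimension vector $\delta=(1,2,2,2,1)$. We have $(\delta,\delta)=4$ and $(\delta,\alpha_3)=(\delta,\alpha_5)=0$.

The coordinates of a module of type $k\fl$ form four $k\times k$ matrices
\[t_1=t_{[4,5],[3,3]},\qquad t_2=t_{[3,3],[1,2]},\qquad t_3=t_{[4,5],[2,4]},\qquad t_4=t_{[2,4],[1,2]}.\]
We denote this module by $z(t_1,t_2,t_3,t_4)$ and abbreviate $z(X)=z(1,X,1,1)$. After a change of basis, a generic module of type $k\fl$ has the form $z(X)$. The next statement is taken from \cite{GS}, see also \cite[\S2.5]{LM25}.

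\begin{lemma}\label{L:GS}
The components $C(\fp')$, $C(\fp'')$ and $C(\fp)$ are the orbit closures of $P'$, $P''$ and $P'\oplus P''$, where $P'$ and $P''$ are the projective covers of $\C_2$ and $\C_4$. For generic $t\in\C$ there is an exact sequence
\[0\to z(t)\to P'\oplus P''\to z(t)\to0.\]
\end{lemma}

\begin{lemma}\label{L:double}
If a $2\times2$ matrix $X$ has a double eigenvalue, then $z(X)\in C(\fp)$.
\end{lemma}
\begin{proof}
We may assume that $X$ is triangular. Since $C(\fp)$ is closed, we may also assume that the eigenvalue $t$ is generic. Then $z(X)$ is a self-extension of $z(t)$. The self-extensions of $z(t)$ are parametrized by a vector space of cocycles. By Lemma \ref{L:GS} this space meets the orbit of $P'\oplus P''$, which is open in $\Lambda(2\delta)$. So all self-extensions lie in the closure of that orbit.
\end{proof}

\begin{lemma}\label{L:family}
Let $z=z(t_1,t_2,t_3,t_4)$ and $z'=z(t_1',t_2',t_3',t_4')$ be of type $\fl$.
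\begin{enumerate}
\item If $t_1t_2t_3't_4'\ne t_1't_2't_3t_4$, then $\Ex(z,z')=0$.
\item The module $z$ is orthogonal to $\C_3$ if $t_1t_2\ne0$, and to $\C_5$ if $t_3\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{E:homQ} we have $e(\fl)=6$. The space $\mathrm{End}_Q(M(\fl))$ is spanned by the maps which act on the four segments by scalars $g_\Delta$, together with the two maps $f_{[2,4],2}\mapsto f_{[1,2],2}$ and $f_{[4,5],4}\mapsto f_{[2,4],4}$. The last two compose to zero with $T$ on either side, so they are $\Pi$-homomorphisms $z\to z'$. The scalars $g_\Delta$ define a $\Pi$-homomorphism if and only if $t'_{\Delta,\Gamma}g_\Delta=t_{\Delta,\Gamma}g_\Gamma$ for the four pairs $\Gamma\prec\Delta$. The determinant of this linear system is $\pm(t_1t_2t_3't_4'-t_1't_2't_3t_4)$. Under the assumption of (1) we therefore have $\dim\Hp(z,z')=2$, and likewise $\dim\Hp(z',z)=2$. Now (1) follows from \eqref{E:CB}.

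In degree $3$, the vector $f_{[3,3],3}$ spans both the kernel and the cokernel of $S$. It is not killed by $T$ if $t_2\neq0$, and it lies in $\im S+\im T$ if $t_1\ne0$. In degree $5$, the vector $f_{[4,5],5}$ lies in $\im S$, and it is not killed by $T$ if $t_3\ne0$. This proves (2).
\end{proof}

We now lengthen one segment of $\fl$. Set
\begin{align*}
\fs_3&=[4,5]+[2,4]+[3,3]+[1,3],&\fr_3&=[4,5]+[2,4]+[1,3],\\
\fs_5&=[4,5]+[2,5]+[3,3]+[1,2],&\fr_5&=[4,4]+[2,5]+[3,3]+[1,2].
\end{align*}
Thus $\gdim\fs_j=\delta+\alpha_j$ and $\gdim\fr_j=\delta$ for $j\in\{3,5\}$.

\begin{lemma}\label{L:modules}
Let $(z,x_3,x_5)\in C(\fl)\times C(\fs_3)\times C(\fs_5)$ be generic, and let $j\in\{3,5\}$.
\begin{enumerate}
\item The socles of $z$, $x_3$ and $x_5$ are $\C_2\oplus\C_4$, $\C_3^2$ and $\C_2\oplus\C_5^2$. Moreover, $\Ex(x_j,\C_j)=0$.
\item The quotient of $x_j$ by a generic submodule $\C_j$ has type $\fr_j$.
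\item The module $z$ is orthogonal to $\C_3$ and $\C_5$, and $x_3$ is orthogonal to $\C_5$.
\item $\Ex(z,x_3)=\Ex(z,x_5)=\Ex(x_3,x_5)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The socle is the kernel of $T$ on the span of the vectors $f_{[a,b],b}$, and one reads it off from \eqref{E:coord}. As in the previous proof, the part of $x_j$ of degree $j$ lies in $\im S+\im T$. Hence $\Hp(x_j,\C_j)=0$, and \eqref{E:CB} gives $\dim\Ex(x_j,\C_j)=0+2-2=0$.

For (2), note that dividing by a generic combination of the last vectors of the two segments ending in $j$ shortens the shorter of these segments. The assertion on $z$ in (3) is Lemma \ref{L:family}(2). The assertion on $x_3$ follows from (1), since no segment of $\fs_3$ begins in $5$.

For (4), consider $z_3=x_3/\C f_{[1,3],3}$ and $z_5=x_5/\C f_{[2,5],5}$. Both have type $\fl$. The only vanishing coordinate of $z_3$ is $t_2$, and the only vanishing coordinate of $z_5$ is $t_3$. By Lemma \ref{L:family}, there are no extensions between any two of $z,z_3,z_5$, and $z_5$ is orthogonal to $\C_3$. Lemma \ref{L:orth} now gives
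\begin{gather*}
\dim\Ex(z,x_j)=\dim\Ex(z,z_j)=0,\\
\dim\Ex(x_3,x_5)=\dim\Ex(x_3,z_5)=\dim\Ex(z_3,z_5)=0.\qedhere
\end{gather*}
\end{proof}

\subsection{Quotients of generic modules}
\begin{prop}\label{P:noquot}
The relation $\fl+\fs_3\onto\fp$ does not hold.
\end{prop}
\begin{proof}
Take $z$ and $x_3$ as in Lemma \ref{L:modules}. The module $z\oplus x_3$ has type $\fl+\fs_3$. Since $\Hp(\C_3,z)=0$, each of its quotients of dimension vector $2\delta$ is of the form $z\oplus x''$ with $x''=x_3/\C_3$. By Lemma \ref{L:orth} we have $\Ex(z,x'')=0$.

Apply Lemma \ref{L:open} with $U$ the complement of $C(\fp')\cup C(\fp'')$, which contains the generic point $z$ of $C(\fl)$. By the Krull--Schmidt theorem, $P'\oplus P''$ has no summand in $U$. Hence some neighbourhood of $z\oplus x''$ misses the orbit of $P'\oplus P''$, and so $z\oplus x''\notin C(\fp)$.
\end{proof}

For the next example we add a vertex $0$ to the quiver. This is harmless, since everything we do is invariant under a simultaneous translation of all segments. Put
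\[\fm_0=2\fl+[2,2]+[0,1],\qquad\fn_0=\fp+[0,1].\]
From \eqref{E:coord} we obtain
\begin{equation}\label{E:eps}
(\varepsilon_0(\fm_0),\dots,\varepsilon_5(\fm_0))=(0,1,2,0,2,0),\qquad\varepsilon_2(\fn_0)=0.
\end{equation}

\begin{prop}\label{P:quot}
We have $\fm_0\onto\fn_0$.
\end{prop}
\begin{proof}
Let $x\in C(\fm_0)$ be generic. We may assume that its coordinates belonging to $2\fl$ are $(1,X,1,1)$. Among the remaining coordinates are the linear forms $\xi=t_{[3,3],[2,2]}$ and $\eta=t_{[1,2],[0,1]}$ on $\C^2$, which are linearly independent, and the scalar $\gamma=t_{[2,2],[0,1]}$. The vectors $f_{[0,1],0}$ and $f_{[0,1],1}$ span a submodule $x_0$.

For $a\in\C^2$ let $f_{[1,2],2}(a)$ be the corresponding linear combination of the two vectors $f_{[1,2],2}$, and put $s_a=f_{[2,2],2}+f_{[1,2],2}(a)$. Then $Ss_a=0$ and $Ts_a=(\gamma+\eta(a))f_{[0,1],1}$. So for $a$ on the affine line $\eta(a)=-\gamma$, the vector $s_a$ spans a submodule $\C_2$, and
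\[x/(x_0+\C s_a)\cong z(X-a\xi).\]
The discriminant of the characteristic polynomial of $X-a\xi$ is
\[(\operatorname{tr}X-\xi(a))^2-4\bigl(\det X-\xi(\operatorname{adj}(X)a)\bigr).\]
The function $\xi(a)$ is a coordinate on our affine line, and the discriminant is a monic quadratic polynomial in it. Choose a zero $a$. By Lemma \ref{L:double}, the module $x'=x/\C s_a$ fits into an exact sequence
\begin{equation}\label{E:ext}
0\to x_0\to x'\to x''\to0,\qquad x''\in C(\fp).
\end{equation}

It remains to show that every extension \eqref{E:ext} lies in $C(\fn_0)$. The module $x_0$ is generated in degree $0$, so $\Hp(x_0,x'')=0$. By \eqref{E:CB}, the difference $\dim\Ex(x'',x_0)-\dim\Hp(x'',x_0)$ is independent of $x''$. Hence so is the dimension of the space of cocycles. The extensions \eqref{E:ext} are therefore parametrized by a vector bundle over $C(\fp)$, which is irreducible. On the dense subset where $x''$ has type $\fp$, the sequence splits over $Q$, because no segment $\Delta$ of $\fp$ satisfies $\Delta\prec[0,1]$. There $x'$ has type $\fn_0$, and the claim follows.
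\end{proof}

\section{Representation theory}\label{S:rep}
Let $\mathbf F$ be a non-archimedean local field, and let $\rho_j$ be the character $|\cdot|^j$ of $\mathbf F^\times$. Normalized parabolic induction for the groups $\mathrm{GL}_m(\mathbf F)$ is denoted by $\times$. Zelevinsky \cite{Zel} attaches to each multisegment $\fm$ an irreducible representation $\Z(\fm)$, such that $\Z([a,b])$ is the socle of $\rho_a\times\dots\times\rho_b$. The representation $\Z(\fm+\fn)$ is always a subquotient of $\Z(\fm)\times\Z(\fn)$. The classes of the $\Z(\fm)$ form a basis of a commutative ring, in which we write $\pi\le\pi'$ if $\pi'-\pi$ has non-negative coefficients.

\subsection{Jacquet modules and the canonical basis}
Let $b_\fm$ be the element of Lusztig's canonical basis \cite{Lus90} given by the intersection complex of the orbit closure of $M(\fm)$. Write
\[b_\fn b_\fk=\sum_\fm c^\fm_{\fn,\fk}b_\fm.\]
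The product is given by convolution, with $\fn$ on the quotient and $\fk$ on the subrepresentation. The coefficients lie in $\mathbb N[v^{\pm1}]$ and are invariant under $v\mapsto v^{-1}$. We abbreviate $c^\fm_{\fn,j}=c^\fm_{\fn,[j,j]}$. The following properties are known.

\begin{theorem}\label{T:can}
\leavevmode
\begin{enumerate}
\item The value $c^\fm_{\fn,\fk}(1)$ is the multiplicity of $\Z(\fn)\otimes\Z(\fk)$ in the corresponding normalized Jacquet module of $\Z(\fm)$.
\item Every exponent of $v$ in $c^\fm_{\fn,\fk}$ is congruent modulo $2$ to $e(\fm)+e(\fn)+e(\fk)+\langle\gdim\fn,\gdim\fk\rangle$.
\item If $M(\fm)$ is the generic extension with quotient $M(\fn)$ and subrepresentation $M(\fk)$, then $c^\fm_{\fn,\fk}\ne0$.
\item If $\varepsilon_j(\fm)\le2$, then $c^\fm_{\fn,j}$ has degree at most $1$. If in addition $\varepsilon_j(\fn)=0$, then it is a constant.
\end{enumerate}
\end{theorem}

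Part (1) is the identification of the $\Z(\fm)$ with the dual canonical basis, see \cite{CG}, \cite{Ari}, \cite{LNT}. Part (2) holds because the intersection complexes have stalks in degrees of a single parity \cite{Lus90} and Hall polynomials are polynomials in $v^2$. Part (3) follows from the decomposition theorem, as the orbit of $M(\fm)$ is dense in the support of the convolution. Part (4) is a special case of \cite[Proposition 5.3.1]{Kas}, combined with the description of the crystal in \cite{KS}. That proposition says that a non-zero $c^\fm_{\fn,j}$ is either the quantum integer $[\varepsilon_j(\fm)]$, in which case $\varepsilon_j(\fn)=\varepsilon_j(\fm)-1$, or has degree at most $\varepsilon_j(\fm)-2$.

We set $\partial_j\Z(\fm)=\sum_\fn c^\fm_{\fn,j}(1)\Z(\fn)$. By the Geometric Lemma, $\partial_j$ is a derivation. It preserves $\le$, and it commutes with $\partial_i$ if $|i-j|>1$. We will use two further standard facts, see \cite{KS} and \cite[\S\S5, 7]{LM25}. First, $\varepsilon_j(\fm)$ is the largest $k$ with $\partial_j^k\Z(\fm)\ne0$. Second, if $\varepsilon_j(\fm)>0$ and $\fn$ is the type of the quotient of a generic $x\in C(\fm)$ by a generic submodule $\C_j$, then $\Z(\fm)\hookrightarrow\Z(\fn)\times\rho_j$.

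\subsection{Intertwining operators}
Let $\fo(\pi,\sigma)$ be the order of the pole at $s=0$ of the standard intertwining operator
\[\sigma|\cdot|^s\times\pi|\cdot|^{-s}\to\pi|\cdot|^{-s}\times\sigma|\cdot|^s.\]
For $\pi=\Z(\fm)$ and $\sigma=\Z(\fn)$ put
\[\fd(\pi,\sigma)=\fo(\pi,\sigma)+\fo(\sigma,\pi)-(\gdim\fm,\gdim\fn).\]
A representation $\pi$ is \emph{$\square$-irreducible} if $\pi\times\pi$ is irreducible. A multisegment $\fm$ is \emph{balanced} if its segments have pairwise distinct beginnings and pairwise distinct ends, and $C(\fm)$ contains a dense orbit. By \cite[Theorem 7.1]{LM18}, this agrees with the combinatorial definition used in \cite{Dro}, and it implies that $\Z(\fm)$ is $\square$-irreducible. Ladders, that is, multisegments in which no segment contains another, are balanced.

\begin{theorem}[{Droschl \cite[Theorem 1]{Dro}}]\label{T:poles}
If $\fm$ or $\fn$ is balanced, then
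\[\fo(\Z(\fm),\Z(\fn))=\hp(C(\fn),C(\fm)),\qquad\fd(\Z(\fm),\Z(\fn))=\ex(C(\fn),C(\fm)).\]
\end{theorem}

The next facts originate in \cite{KKKO}. For the present setting see \cite[\S2]{LM18} and \cite[\S4]{Dro}.

\begin{lemma}\label{L:KKKO}
Let $\sigma,\sigma',\sigma''$ and $\tau$ be irreducible.
\begin{enumerate}
\item If $\sigma\hookrightarrow\sigma'\times\sigma''$, then $0\le\fd(\sigma,\tau)\le\fd(\sigma',\tau)+\fd(\sigma'',\tau)$.
\item If $\sigma$ is $\square$-irreducible and $\fd(\sigma,\tau)=0$, then $\sigma\times\tau$ is irreducible.
\item Suppose that $\sigma\hookrightarrow\sigma'\times\sigma''$, that $\sigma'$ and $\sigma''$ are $\square$-irreducible, and that $\sigma\times\sigma'$ or $\sigma\times\sigma''$ is irreducible. Then $\sigma$ is $\square$-irreducible.
\item Let $0\ne A\subseteq\sigma'\times\sigma$ and $A'\subseteq\sigma\times\sigma''$ be subrepresentations with $A\times\sigma''\subseteq\sigma'\times A'$. Then $A'=\sigma\times\sigma''$.
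\end{enumerate}
\end{lemma}

From now on we let $\pi=\Z(\fl)$, $\pi_+=\Z(2\fl)$, $\pi_-=\Z(\fp)$ and $\sigma_j=\Z(\fs_j)$. Leclerc's example \cite{Lec}, in the form given in \cite[\S3.2]{LM20}, states that
\begin{equation}\label{E:Lec}
\pi\times\pi=\pi_+\oplus\pi_-,\qquad\pi_-=\Z(\fp')\times\Z(\fp'').
\end{equation}

\begin{prop}\label{P:irr}
The representations $\pi\times\pi_-$, $\pi\times\sigma_3$ and $\pi\times\sigma_3\times\sigma_5$ are irreducible.
\end{prop}
\begin{proof}
The multisegments $\fp'$ and $\fp''$ are ladders, and their generic modules are projective. Applying Theorem \ref{T:poles} and Lemma \ref{L:KKKO}(2) twice, we see that $\pi\times\Z(\fp')\times\Z(\fp'')$ is irreducible.

By Lemma \ref{L:modules}(2) we have $\sigma_j\hookrightarrow\Z(\fr_j)\times\rho_j$. The multisegment $\fr_3$ is a ladder. In $\fr_5$ the beginnings are distinct, the ends are distinct, and the three pairs $\Gamma\prec\Delta$ form a tree. Rescaling the segments therefore makes all non-zero coordinates equal to $1$, so $\fr_5$ is balanced as well. By Lemma \ref{L:modules}(1) and Theorem \ref{T:poles} we have $\fd(\rho_j,\sigma_j)=0$. Hence $\sigma_j\times\rho_j$ is irreducible, and $\sigma_j$ is $\square$-irreducible by Lemma \ref{L:KKKO}(3).

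Now let $(j,\fn,x)$ be either $(3,\fl,z)$ or $(5,\fl+\fs_3,z\oplus x_3)$, with $z,x_3,x_5$ as in Lemma \ref{L:modules}. The module $x$ lies in $C(\fn)$, is orthogonal to $\C_j$, and satisfies $\Ex(x,x_j)=0$. Thus $\ex(C(\fn),C([j,j]))=0$, and Lemma \ref{L:orth} gives $\ex(C(\fn),C(\fr_j))=0$. By Theorem \ref{T:poles},
\[0\le\fd(\sigma_j,\Z(\fn))\le\fd(\Z(\fr_j),\Z(\fn))+\fd(\rho_j,\Z(\fn))=0.\]
So $\Z(\fn)\times\sigma_j$ is irreducible. The first case shows that $\pi\times\sigma_3=\Z(\fl+\fs_3)$, and the second case then gives the last claim.
\end{proof}

\begin{rem}
Theorem \ref{T:poles} has recently been extended to all components with a dense orbit in \cite{Dro26}, see also \cite{LM26}. This would shorten the proof above, but we do not rely on it.
\end{rem}

\subsection{Computation of structure constants}
\begin{prop}\label{P:const}
\leavevmode
\begin{enumerate}
\item $c^{\fl+\fs_3}_{\fp,3}\ne0$.
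\item $c^{\fm_0}_{\fn_0,2}=0$.
\item Let $\fm=\fl+\fs_3+\fs_5$, $\fn=\fl+\fp$ and $\fk=[3,3]+[5,5]$. Then $c^\fm_{\fn,\fk}$ is a constant, and it is at least $2$.
\end{enumerate}
\end{prop}
\begin{proof}
For $j\in\{3,5\}$ exactly one segment of $\fl$ ends in $j-1$, and $\fs_j$ is obtained by lengthening it. So $M(\fs_j)$ is the generic extension with quotient $M(\fl)$ and subrepresentation $M([j,j])$. Theorem \ref{T:can}(3) and Lemma \ref{L:modules}(1) give
\[\partial_j\sigma_j\ge\pi,\qquad\partial_3\pi=\partial_5\pi=\partial_5\sigma_3=\partial_3\sigma_5=0.\]

(1) By Proposition \ref{P:irr} and \eqref{E:Lec},
\[\partial_3\Z(\fl+\fs_3)=\pi\times\partial_3\sigma_3\ge\pi\times\pi\ge\Z(\fp).\]

(2) By \eqref{E:eps} and Theorem \ref{T:can}(4), the coefficient is a constant. We show that it involves only odd powers of $v$. By \eqref{E:homQ}, the spaces $\ho_Q(M(\fp),M(\Delta))$ for $\Delta=[1,4],[2,5],[1,2],[2,3],[3,4],[4,5]$ have dimensions $4,2,4,3,2,1$. Thus $e(\fp)=16$, while $e(2\fl)=4e(\fl)=24$. Adding $[0,1]$ increases both numbers by $3$. Adding $[2,2]$ to $2\fl+[0,1]$ contributes a further $5$. Hence $e(\fn_0)=19$ and $e(\fm_0)=32$. Finally, $\langle\gdim\fn_0,\alpha_2\rangle=4-3=1$. Since $32+19+1+1$ is odd, Theorem \ref{T:can}(2) gives the claim.

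(3) By Proposition \ref{P:irr} we have $\Z(\fm)=\pi\times\sigma_3\times\sigma_5$ and $\Z(\fn)=\pi\times\pi_-\cong\pi_-\times\pi$. Consider the subrepresentation $\pi_-\times\pi$ of
\[\pi\times\pi\times\pi=(\pi\times\pi_+)\oplus(\pi\times\pi_-).\]
By Lemma \ref{L:KKKO}(4) it is not contained in the second summand. Being irreducible, it embeds into the first one. Therefore
\begin{equation}\label{E:two}
\pi\times\pi\times\pi\ge2\,\Z(\fn).
\end{equation}
Note that $\varepsilon_3(\fn)=0$ and $\varepsilon_3(\fm)=\varepsilon_5(\fm)=2$. Since $b_\fk=b_{[3,3]}b_{[5,5]}$, we have
\[c^\fm_{\fn,\fk}=\sum_\fq c^\fq_{\fn,3}\,c^\fm_{\fq,5}.\]
If $c^\fm_{\fq,5}\ne0$, then $\partial_3^3\Z(\fq)\le\partial_5\partial_3^3\Z(\fm)=0$, so $\varepsilon_3(\fq)\le2$. By Theorem \ref{T:can}(4), in each non-zero term the first factor is a constant and the second has degree at most $1$. Thus $c^\fm_{\fn,\fk}$ has degree at most $1$.

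Next, $\partial_5\Z(\fm)\ge\pi\times\pi\times\sigma_3$. Every constituent $\Z(\fq)$ of the right side has $\varepsilon_5(\fq)=0$, so $c^\fm_{\fq,5}$ is a constant for these $\fq$. The constant term of $c^\fm_{\fn,\fk}$ is therefore at least the multiplicity of $\Z(\fn)$ in $\partial_3(\pi\times\pi\times\sigma_3)$. By \eqref{E:two} this multiplicity is at least $2$. Theorem \ref{T:can}(2) now excludes the terms $v^{\pm1}$.
\end{proof}

\section{Flags and Kazhdan--Lusztig cells}\label{S:flags}
We return to arbitrary $N$. A \emph{flag} $F$ is a chain of subspaces $0=F_0\subseteq F_1\subseteq\dots\subseteq F_{N+1}=\C^n$. Its type is the composition $\mu$ with $\mu_i=\dim F_i/F_{i-1}$. Let $\cF_\mu$ be the variety of flags of type $\mu$, let $W_\mu\subseteq\Sn$ be the Young subgroup, and let $w_\mu$ be its longest element. We define $\varpi_\mu\in\mathbb N[v^{\pm1}]$ by $\uH_{w_\mu}^2=\varpi_\mu\uH_{w_\mu}$, and we set
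\[\fu_F=\{e\in\mathfrak{gl}_n:eF_i\subseteq F_{i-1}\text{ for all }i\}.\]

The relative position of the complete flags $(\mathrm{span}\{e_k:k\le i\})_i$ and $(\mathrm{span}\{e_k:w(k)\le i\})_i$ is defined to be $w$, where $e_1,\dots,e_n$ is the standard basis. For a $\mathrm{GL}_n(\C)$-orbit $O\subseteq\cF_\mu\times\cF_\lambda$, let $w(O)$ be the relative position of generic refinements of a pair in $O$. This identifies the orbits with the longest representatives of $W_\lambda\backslash\Sn/W_\mu$. If $F$ is the standard flag of type $\mu$, then
\begin{equation}\label{E:V}
\cV_{w(O)}=\overline{\textstyle\bigcup_{F':\,(F,F')\in O}\,\fu_F\cap\fu_{F'}}.
\end{equation}
Indeed, $\fu_F\cap\fu_{F'}$ is the conormal space of $O$ at $(F,F')$, and conormal bundles are compatible with pullback to complete flags.

We also use the geometric description of the Hecke algebra. Suppose that $y,u,w$ belong to orbits $O_y\subseteq\cF_\mu\times\cF_\nu$, $O_u\subseteq\cF_\nu\times\cF_\lambda$ and $O_w\subseteq\cF_\mu\times\cF_\lambda$. Then $h_{u,y,w}/\varpi_\nu$ is the graded multiplicity of $\mathrm{IC}(O_w)$ in the convolution $\mathrm{IC}(O_y)*\mathrm{IC}(O_u)$, \emph{cf.} \cite{BLM}, \cite{WilS}.

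\subsection{Nested flags}
We call a pair $(F,F')$ \emph{nested} if $F'_i\subseteq F_i$ for all $i$. Then $F/F'=\bigoplus_{i=1}^NF_i/F_i'$ is a representation of $Q$, with $S$ induced by the identity of $\C^n$. Every $e\in\fu_F\cap\fu_{F'}$ induces an operator $T$ and makes $F/F'$ a $\Pi$-module.

Choose a basis of $\C^n$ adapted to both flags. A basis vector which enters $F$ at step $a$ and enters $F'$ at step $b+1>a$ contributes the segment $[a,b]$ to $F/F'$. It follows that, for flags of given types, the nested pairs with $F/F'\cong M(\fm)$ form a single orbit $O_\fm$ whenever there are any.

\begin{lemma}\label{L:nested}
Let $O_\fn\subseteq\cF_\mu\times\cF_\nu$ and $O_\fm\subseteq\cF_\mu\times\cF_\lambda$ be non-empty, and put $y=w(O_\fn)$ and $w=w(O_\fm)$.
\begin{enumerate}
\item Let $F$ be the standard flag of type $\mu$. Then $\cV_y$ is the set of $e\in\fu_F$ for which there is a flag $F''\subseteq F$ with $e\in\fu_{F''}$ and $F/F''\in C(\fn)$.
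\item Let $\gdim\fk=\gdim\fm-\gdim\fn$. If $O_\fk\subseteq\cF_\nu\times\cF_\lambda$ is empty, then $c^\fm_{\fn,\fk}=0$. Otherwise $h_{u,y,w}=\varpi_\nu c^\fm_{\fn,\fk}$ for $u=w(O_\fk)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a graded space $V$ with $V_{N+1}=0$. We regard $F$ as a projective representation of the quiver $1\to\dots\to N+1$. Let $Y$ be the variety of pairs $(S,\phi)$, where $S$ is an operator of degree $1$ on $V$ and $\phi\colon F\to(V,S)$ is a surjective morphism. Since $F$ is projective, $Y$ is open in a vector bundle over the space of all $S$. The map $(S,\phi)\mapsto\ker\phi$ is a principal $G_{\gdim V}$-bundle over the variety of subflags of $F$ of the corresponding type.

Consequently, the intersection complex attached to a multisegment pulls back, up to a shift, to the intersection complex of the corresponding orbit of nested pairs, or to zero if that orbit is empty. Moreover, the flags between $F'$ and $F$ are the same as the subrepresentations of $F/F'$. So (2) follows by proper base change.

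For (1), take $\gdim V=\gdim\fn$. Let $\tilde Y$ be the variety of tuples $(S,T,\phi,e)$ with
\[(S,T)\in\Lambda(\gdim\fn),\qquad(S,\phi)\in Y,\qquad e\in\fu_F,\qquad\phi e=T\phi.\]
Write $F[-1]_i=F_{i-1}$ and $V[-1]_i=V_{i-1}$. Then $\fu_F=\ho(F,F[-1])$, and composition with $\phi$ maps this space onto $\ho(F,V[-1])$ because $F$ is projective. The latter space contains $T\phi$, and its dimension does not depend on $S$. Hence $\tilde Y$ is an affine bundle over an open subset of a vector bundle over $\Lambda(\gdim\fn)$. In particular, the projection $\tilde Y\to\Lambda(\gdim\fn)$ is open.

The tuples of type $\fn$ are therefore dense in the preimage of $C(\fn)$. This means that the union in \eqref{E:V}, taken for $O_\fn$, is dense in the set described in (1). That set is closed because $\cF_\nu$ is projective.
\end{proof}

Fix integers $k_1,\dots,k_N\ge0$ with $n=\sum_j(N+1-j)k_j$. Let $e_0\in\mathfrak{gl}_n$ be nilpotent with $k_j$ Jordan blocks of size $N+1-j$ for each $j$. The flag $F^0_i=\im e_0^{N+1-i}$ has type $\lambda$, where $\lambda_i=\sum_{j<i}k_j$. We keep this $\lambda$ from now on.

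For any flag $F'$ and any $e\in\fu_{F'}$ we have $\im e^{N+1-i}\subseteq F'_i$. If $F'\in\cF_\lambda$, we call $e$ \emph{tight for $F'$} if equality holds for all $i$. The tight elements form a non-empty open subset of $\fu_{F'}$. They are all conjugate to $e_0$, and each of them determines $F'$. So they form a single orbit under the stabilizer of $F'$. Clearly,
\begin{equation}\label{E:tight}
\text{if $e$ is tight for $F'$ and $e\in\fu_{F''}$, then $F'\subseteq F''$.}
\end{equation}
We call an orbit $O\subseteq\cF_\nu\times\cF_\lambda$ \emph{tight} if, for $(F'',F')\in O$, the space $\fu_{F''}\cap\fu_{F'}$ contains an element which is tight for $F'$.

\begin{lemma}\label{L:tight}
\leavevmode
\begin{enumerate}
\item An orbit $O\subseteq\cF_\nu\times\cF_\lambda$ is tight if and only if $w(O)\sim_Rw_\lambda$. In this case $O=O_\fk$ for some multisegment $\fk$.
\item Let $x$ be a $\Pi$-module with $\dim\Hp(\C_j,x)\le k_j$ for all $j$. Then there is a flag $F\supseteq F^0$ with $e_0\in\fu_F$ and $F/F^0\cong x$.
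\end{enumerate}
\end{lemma}
\begin{proof}
Let $F'$ be the standard flag of type $\lambda$, and apply \eqref{E:V} to the transpose of $O$. We find that $\cV_{w(O)^{-1}}\subseteq\fu_{F'}=\cV_{w_\lambda}$, with equality if and only if $O$ is tight. Now (1) follows from \eqref{E:cells} and \eqref{E:tight}.

For (2), let $K_i=\ker e_0^i$. A Jordan block of size $r=N+1-j$ contributes to $K/F^0$ a direct summand with basis
\[\{(i,m):0\le m<r,\ r\le i+m\le N\},\qquad S(i,m)=(i+1,m),\qquad T(i,m)=(i-1,m+1).\]
Here $(i,m)$ has degree $i$ and stands for $e_0^m$ applied to a generator of the block. This rectangular module is the injective hull of $\C_j$. Hence $x$ embeds into $K/F^0$, and we let $F$ be the preimage of its image.
\end{proof}

\subsection{From multisegments to permutations}
Set $n(\fm)=\sum_j(N+1-j)\varepsilon_j(\fm)$.

\begin{theorem}\label{T:transfer}
Let $\fm$ and $\fn$ be multisegments. Assume that, for each $a$, the multisegment $\fn$ has at most as many segments beginning in $a$ as $\fm$ has. Then for every $n\ge n(\fm)$ there are $y,w\in\Sn$ with the following properties.
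\begin{enumerate}
\item $\cV_y\supseteq\cV_w$ if and only if $\fm\onto\fn$.
\item $I_y\subseteq I_w$ if and only if $c^\fm_{\fn,\fk}\ne0$ for some $\fk$.
\item Suppose that there is exactly one multisegment $\fk$ of dimension vector $\gdim\fm-\gdim\fn$, and that $c=c^\fm_{\fn,\fk}$ is a non-zero constant. Then $\theta_{y^{-1}}L_w\cong M^{\oplus c}$ for some $M\ne0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $k_j=\varepsilon_j(\fm)$ for $j<N$, and $k_N=\varepsilon_N(\fm)+n-n(\fm)$. By Lemma \ref{L:tight}(2), every generic $x\in C(\fm)$ is of the form $F/F'$, with $T$ induced by an element which is tight for $F'\in\cF_\lambda$. The type $\mu$ of $F$ depends only on $\lambda$ and $\fm$, and we may take $F$ to be the standard flag. In particular, $O_\fm\subseteq\cF_\mu\times\cF_\lambda$ is non-empty and tight.

The projective representation $F$ surjects onto $M(\fm)$. By assumption the top of $M(\fn)$ is a summand of the top of $M(\fm)$, so $F$ also surjects onto $M(\fn)$. Thus $O_\fn\subseteq\cF_\mu\times\cF_\nu$ is non-empty for a suitable $\nu$. We put
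\[y=w(O_\fn),\qquad w=w(O_\fm).\]

(1) Suppose that $\fm\onto\fn$. Let $(F,F')\in O_\fm$ and $e\in\fu_F\cap\fu_{F'}$. The $\Pi$-module $F/F'$ has a quotient $F/F''$ in $C(\fn)$, so $e\in\cV_y$ by Lemma \ref{L:nested}(1). By \eqref{E:V} we get $\cV_w\subseteq\cV_y$.

Conversely, suppose that $\cV_w\subseteq\cV_y$. Write a generic $x\in C(\fm)$ as $F/F'$, with $T$ induced by a tight element $e$. Then $e\in\cV_w\subseteq\cV_y$. So there is a flag $F''\subseteq F$ with $e\in\fu_{F''}$ and $F/F''\in C(\fn)$. By \eqref{E:tight} we have $F'\subseteq F''$, and hence $F/F''$ is a quotient of $x$.

(2) If $c^\fm_{\fn,\fk}\ne0$, then $y\le_Lw$ by Lemma \ref{L:nested}(2). Conversely, suppose that $\uH_w$ occurs in $\uH_{u'}\uH_y$. We have $\uH_{w_\nu}\uH_y=\varpi_\nu\uH_y$ and $\uH_{w_\lambda}\uH_w=\varpi_\lambda\uH_w$. By positivity, $\uH_w$ also occurs in $(\uH_{w_\lambda}\uH_{u'}\uH_{w_\nu})\uH_y$. Hence $h_{u,y,w}\ne0$ for some $u$ which is longest in $W_\lambda uW_\nu$. For this $u$,
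\[w_\lambda\le_Ru\le_Rw\sim_Rw_\lambda,\]
where the last relation holds because $O_\fm$ is tight. By Lemma \ref{L:tight}(1) we have $u=w(O_\fk)$ for some $\fk$. Then $c^\fm_{\fn,\fk}\neq0$ by Lemma \ref{L:nested}(2).

(3) Let $\cO_\nu$ be an integral block of category $\cO$ whose dominant weight has stabilizer $W_\nu$ for the dot action. Let $\Ton\colon\cO_0\to\cO_\nu$ and $\Tout\colon\cO_\nu\to\cO_0$ be the translation functors. We need the following standard facts on graded category $\cO$, see \cite{BG}, \cite{BGS}, \cite{Str}, \cite{WilS}.
\begin{itemize}
\item Both blocks are module categories over non-negatively graded algebras which are semisimple in degree $0$. Projective functors admit graded lifts, which we normalize to commute with the duality.
\item The functors $\theta_y$ and $\theta_{y^{-1}}$ are biadjoint. For any three permutations $u,y,w$, the graded multiplicity of $L_u$ in $\theta_{y^{-1}}L_w$ is $h_{u,y,w}$.
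\item The functors $\Ton$ and $\Tout$ are biadjoint up to shift, and $\Ton\Tout\cong\varpi_\nu\cdot\mathrm{Id}$. The modules $L'_u=\Ton L_u$, for $u$ longest in $uW_\nu$, are the simple objects of $\cO_\nu$. All other $L_u$ are killed by $\Ton$.
\item Since $y^{-1}$ is longest in $y^{-1}W_\nu$, we have $\theta_{y^{-1}}\cong\Tout\theta'$ for a projective functor $\theta'\colon\cO_0\to\cO_\nu$.
\end{itemize}
Put $M'=\theta'L_w$. By these facts, the graded multiplicity of $L'_u$ in $M'$ is $h_{u,y,w}/\varpi_\nu$.

Suppose that $L'_u$ occurs in the top or in the socle of $M'$. Then $h_{u,y,w}\neq0$, so $u\le_Rw$. By adjunction there is a non-zero morphism, in one direction or the other, between $\Tout M'=\theta_{y^{-1}}L_w$ and $L_u$. Hence there is one between $L_w$ and $\theta_yL_u$. Thus $h_{w,y^{-1},u}\ne0$, and $w\le_Ru$.

We conclude that $u\sim_Rw\sim_Rw_\lambda$. Left descent sets are constant on right cells, so $u$ is longest in $W_\lambda uW_\nu$. By Lemma \ref{L:tight}(1) and the uniqueness of $\fk$, we get $u=w(O_\fk)$. By Lemma \ref{L:nested}(2), the graded multiplicity of $L_u'$ in $M'$ is the constant $c$.

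So the top and the socle of $M'$ are both concentrated in degree $0$. The first fact shows that $M'$ vanishes in negative degrees, and the second that it vanishes in positive degrees. Therefore $M'$ is semisimple, and $M'\cong(L'_u)^{\oplus c}$ for $u=w(O_\fk)$. We take $M=\Tout L'_u$.
\end{proof}

\subsection{Proof of the main theorems}
We apply Theorem \ref{T:transfer} to the following three pairs. In each case the assumption on the beginnings of the segments is visibly satisfied.
\[\begin{array}{c|c|c|c|c}
\fm&\fn&\gdim\fm-\gdim\fn&\text{generic socle in }C(\fm)&n(\fm)\\\hline
\fl+\fs_3&\fp&\alpha_3&\C_2\oplus\C_3^2\oplus\C_4&12\\
\fm_0&\fn_0&\alpha_2&\C_1\oplus\C_2^2\oplus\C_4^2&17\\
\fl+\fs_3+\fs_5&\fl+\fp&\alpha_3+\alpha_5&\C_2^2\oplus\C_3^2\oplus\C_4\oplus\C_5^2&18
\end{array}\]
The socle in the second row is given by \eqref{E:eps}. The other two follow from Lemma \ref{L:modules}(1) and Proposition \ref{P:irr}, since $\varepsilon_j$ is additive on irreducible products. The last vertex is $5$ in all three cases, so each summand $\C_j$ contributes $6-j$ to $n(\fm)$.

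\begin{proof}[Proof of Theorem \ref{T:order}]
For the first pair, Propositions \ref{P:const}(1) and \ref{P:noquot} give $I_y\subseteq I_w$ and $\cV_y\not\supseteq\cV_w$. For the second pair, $[2,2]$ is the only multisegment of dimension vector $\alpha_2$. So Propositions \ref{P:quot} and \ref{P:const}(2) give $\cV_y\supseteq\cV_w$ and $I_y\not\subseteq I_w$.

It remains to write out the first pair for $n=12$. Here
\[\lambda=(0,0,1,3,4,4),\qquad\mu=(2,2,2,2,2,2),\qquad\nu=(0,0,2,2,4,4).\]
For $a=1,\dots,6$, the two basis vectors which enter the first flag at step $a$ enter the second flag at the steps
\begin{align*}
&\{5,3\},\ \{6,4\},\ \{5,3\},\ \{6,4\},\ \{5,5\},\ \{6,6\}&&\text{for }O_\fn,\\
&\{4,3\},\ \{5,5\},\ \{4,4\},\ \{6,6\},\ \{5,5\},\ \{6,6\}&&\text{for }O_\fm.
\end{align*}
The longest elements of the corresponding double cosets are the permutations $y$ and $w$ in the statement.
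\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ind}]
The only multisegment of dimension vector $\alpha_3+\alpha_5$ is $\fk=[3,3]+[5,5]$. So the first claim follows from Theorem \ref{T:transfer}(3) and Proposition \ref{P:const}(3), applied to the third pair, after renaming $y^{-1}$ as $y$.

For the second claim, replace each of $\fm,\fn,\fk$ by the sum of its translates by $0,6,\dots,6(r-1)$. No arrow joins the supports of two different translates. Hence the new $\fk$ is still determined by its dimension vector, and the structure constant becomes $c^r$.
\end{proof}

\begin{rem}
(1) The recording tableaux of the permutations $y$ and $w$ in Theorem \ref{T:order}(1) are
\[\begin{matrix}1&3&5&7\\2&4&9&11\\6&8\\10&12\end{matrix}\qquad\text{and}\qquad\begin{matrix}1&3&7&11\\2&4&8\\5&9&12\\6&10\end{matrix}\ .\]

(2) In view of the computations in \cite{Mel}, Conjecture \ref{C:order} is now undecided only for $n=11$. We do not claim that the bounds $17$ and $18$ are optimal. Theorem \ref{T:ind} does not decide K{\aa}hrstr\"om's conjecture, but it rules out deducing it from Conjecture \ref{C:ind}.
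\end{rem}

\end{document}
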